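\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title{Peyre's formula for curves on blow-ups of toric varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns Manin's conjecture over function fields, in the refined form in which all heights are prescribed at once.

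Let $C$ be a curve and $X$ a smooth projective variety of Fano type, both over $\FF_q$. The prediction of Batyrev, Manin and Peyre is that, once an exceptional set is removed, the number of morphisms $C\to X$ of class $\beta$ behaves like
$$\tau(X)\, q^{-K_X\cdot\beta}.$$
Here $\tau(X)$ is the Tamagawa number, and $\beta$ goes to infinity inside the dual of the effective cone; see \cite{Pey1}, \cite{Pey2}, \cite{Bou2}. Most of the known cases rest on a group action with a dense orbit, on an explicit Cox ring, or on the circle method. None of these is available for the blow-up of a projective space along an arbitrary subvariety.

We consider all smooth projective varieties $X$ which have a birational morphism to a smooth split toric variety. The main result, Theorem \ref{main}, proves the predicted formula for such an $X$, together with equidistribution, for all $\beta$ in a non-empty open cone. There is no restriction on $q$, on the genus of $C$, on the dimension of $X$ or on the morphism. The exceptional divisors need not be geometrically irreducible, and $-K_X$ need not even be big.

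For example, let $X$ be the blow-up of $\PP^2$ in six rational points and let $C=\PP^1$. Consider the curves of degree $d$ with multiplicities $e_1,\ldots,e_6$ at these points. In the cone $e_j>0$, $\sum e_j<d$, their number is asymptotic to
$$q^{3d-\sum e_j}\cdot\frac{q^2}{(1-q^{-1})^7}\prod_v\Bigl(1-\frac1{q_v}\Bigr)^7\Bigl(1+\frac7{q_v}+\frac1{q_v^2}\Bigr),$$
where $v$ runs over the places of $\PP^1$. A split smooth cubic surface has $72$ such cones, and together they account for exactly $1/16$ of the constant in Manin's conjecture.

As a consequence we obtain, for every $X$ as above, the lower bound in Manin's conjecture with the predicted power of the logarithm. We do not prove the whole conjecture: our cone is usually smaller than the dual of the effective cone, and we obtain no upper bound outside of it.

Toric varieties themselves were treated by Bourqui \cite{Bou1}, who also counted curves in subcones on some varieties with explicit Cox rings \cite{Bou3}. Faisant \cite{Fai} proved a motivic form of the prediction for compactifications of vector groups. The works closest to ours are that of Das and Tosteson \cite{DT}, on the homology of spaces of complex curves on $\PP^n$ blown up at points, and that of Das, Lehmann, Tanimoto and Tosteson \cite{DLTT}, who count rational curves on split quartic del Pezzo surfaces for large $q$. Like them, we sort the curves by their divisors of contact with the exceptional locus, and for split surfaces and large $q$ our result overlaps with what their method gives. Over number fields, lower bounds of the predicted order for surfaces with a conic bundle are due to Frei, Loughran and Sofos \cite{FLS}. We know of no earlier result for arbitrary centres, in any dimension.

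Our method does not use the Cox ring of $X$ or the cohomology of moduli spaces. We stratify the formal arcs in the Cox space of the toric variety by their contact with the exceptional divisor. Each stratum is described by a congruence whose modulus is linear in the contact. Further contact is excluded by the geometric sieve of Ekedahl \cite{Ek} and Poonen \cite{Poo}, which we need uniformly in congruences of modulus comparable to the degree.

\section{Curves on toric varieties (after Cox).}

\subsection{Notation.}
Let $k=\FF_q$. Let $C$ be a smooth projective geometrically connected curve over $k$, with genus $g$, function field $K$ and class number $h$. For a place $v$ we write $\CO_v=\FF_v[[t]]$ for the completed local ring and $q_v=q^{\deg v}$. The zeta function $Z(C,u)$ satisfies
\begin{equation}\label{kappa}
\kappa:=\lim_{u\to1/q}(1-qu)Z(C,u)=\frac{h\,q^{1-g}}{q-1}.
\end{equation}

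If $V$ is a smooth $k$-variety of dimension $n$, then $V(\CO_v)$ carries the measure $\mu_v$ for which each fibre of $V(\CO_v)\to V(\CO_v/t^m)$ has mass $q_v^{-nm}$. For affine space we denote it by $\vol$. All implied constants below are independent of $v$.

\subsection{The quotient construction.}
Let $Y$ be a smooth projective split toric variety of dimension $n$ and Picard rank $r$. Let $D_1,\ldots,D_N$ be its boundary divisors, so that $N=n+r$ and $-K_Y=\sum D_i$. The torus $T=\Hom(\Pic Y,\mathbb{G}_m)$ acts diagonally on $\Aff^N$, and there is a $T$-torsor
$$p:\Aff^N-Z_0\longrightarrow Y,$$
where $Z_0$ is a union of coordinate subspaces of codimension at least $2$.

A $T$-torsor $\lambda$ on $C$ has a degree $d\in\Hom(\Pic Y,\ZZ)$, and there are $h^r$ isomorphism classes of each degree. It determines line bundles $L_1,\ldots,L_N$ of degrees $d_i=d(D_i)$. We use the following result of \cite{Cox}.

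\begin{prop}\label{cox}
Morphisms $C\to Y$ of class $d$ correspond bijectively to pairs consisting of the class of a torsor $\lambda$ of degree $d$ and a $T(k)$-orbit of sections $s\in\bigoplus H^0(C,L_i)$ which nowhere meet $Z_0$. The group $T(k)$, of order $(q-1)^r$, acts freely on these sections. \qed
\end{prop}

\subsection{Trivializations.}\label{triv}
Fix a divisor $A_0$ of degree $1$ on $C$ and a finite set of divisors representing $\Pic^0C$. Let $S_0$ be the union of their supports. Every line bundle of degree $m$ is represented by $mA_0$ plus one of the chosen divisors. Applying this to a basis of $\Pic Y$, we trivialize $\lambda$ outside $S_0$.

Suppose that all $d_i\ge0$ and that $D=\max d_i$ is positive. The $D_i$ generate $\Pic Y$, so the sections of the $L_i$ become functions which are regular outside $S_0$ and have poles of order $O(D)$. We also choose trivializations of $\lambda$ over $\CO_v$ for $v\in S_0$. A section $s$ then gives an arc $s_v\in\CO_v^N$ at every place.

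\section{Contact with the exceptional divisor.}

From now on $\pi:X\to Y$ is a birational morphism, where $X$ is a smooth projective $k$-variety. Let $W\subset Y$ be the locus where $\pi^{-1}$ is not defined. It has codimension at least $2$. Since $Y$ is smooth, $\pi^{-1}(W)$ is the support of a reduced divisor $E$. Let $E_1,\ldots,E_l$ be its irreducible components over $k$, and let $f_j$ be the number of geometric components of $E_j$. Then
$$\Pic X=\pi^*\Pic Y\oplus\bigoplus\ZZ E_j,\qquad K_X=\pi^*K_Y+\sum a_jE_j$$
for some integers $a_j$. We put $\rho=r+l$ and
$$Z=Z_0\cup p^{-1}(W)\subset\Aff^N.$$
The set $Z$ is closed, $T$-stable and of codimension at least $2$.

An arc $x\in X(\CO_v)$ which is not contained in $E$ has a \emph{contact vector} $e(x)\in\ZZ_{\ge0}^l$. Its $j$-th entry is the order of vanishing along $x$ of an equation of $E_j$. The arcs contained in $E$ form a null set. We write $|e|=\sum e_j$ and $a\cdot e=\sum a_je_j$. By properness, $\pi$ identifies the arcs of $X$ not contained in $E$ with the arcs of $Y$ not contained in $W$.

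A vector $e\in\ZZ^l$ will be called \emph{admissible} if $f_j\mid e_j$ for all $j$.

\begin{lem}\label{adm}
The vector $(\deg v)\,e(x)$ is admissible.
\end{lem}

\begin{proof}
Its $j$-th entry is the dimension over $k$ of the ring of the scheme $x^{-1}(E_j)$. After extension of scalars to $\bar k$, this is a sum of $f_j$ contributions, one from each geometric component. They are permuted transitively by the Galois group, so they are equal.
\end{proof}

\begin{lem}\label{tail}
There is $\gamma>0$ such that the following estimates hold.
\begin{itemize}
\item[(i)] The set of $x$ for which $e(x)$ is the $j$-th unit vector has measure $f_j(v)q_v^{-1}+O(q_v^{-3/2})$. Here $f_j(v)=f_j$ if $f_j\mid\deg v$, and $f_j(v)=0$ otherwise.
\item[(ii)] For $m\ge2$, the set of $x$ with $|e(x)|\ge m$ has measure $O(\min(q_v^{-2},q_v^{-\gamma m}))$.
\end{itemize}
\end{lem}

\begin{proof}
The arcs in (i) are those which meet $E$ transversally at a smooth point of $E$ lying on $E_j$. Each such $\FF_v$-point contributes $(q_v-1)q_v^{-n-1}$. By the Lang--Weil estimate \cite{LW}, there are $f_j(v)q_v^{n-1}+O(q_v^{n-3/2})$ of them.

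If $|e(x)|\ge2$, then $x$ either passes through one of the $O(q_v^{n-2})$ singular points of $E$, or is tangent to $E$ at a smooth point. This gives the bound $O(q_v^{-2})$.

For the other bound, cover $X$ by finitely many affine open sets $V$ with \'etale maps $u:V\to\Aff^n$. Choose a non-zero polynomial $\Phi$ over $k$ which vanishes on $u(E\cap V)$. As $E$ is reduced, $\Phi(u(x))$ has order at least $|e(x)|$. The map $u$ preserves the measure on each residue disc, and boundedly many discs have the same image. So it suffices to bound the volume of the set of $z\in\CO_v^n$ with $\Phi(z)\equiv0\bmod t^m$.

After a substitution $z_i\mapsto z_i+z_n^{c_i}$ for $i<n$, which preserves volume, we may assume that $\Phi$ is monic in $z_n$, say of degree $\nu$. With $z_1,\ldots,z_{n-1}$ fixed, $z_n$ must lie within distance $q_v^{-m/\nu}$ of one of $\nu$ roots. The volume is therefore at most $\nu q_v^{-m/\nu}$.
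\end{proof}

\subsection{Local conditions.}\label{omega}
We fix a finite set $S$ of places, an integer $m_0\ge1$, and a set
$$\Omega=\prod_v\Omega_v\subset\prod_vX(\CO_v).$$
For $v\in S$ we require $\Omega_v$ to be a union of classes modulo $t^{m_0}$. For $v\notin S$ we require $\Omega_v=X(\CO_v)$. Put
$$w_v(e)=(1-q_v^{-1})^r\,\mu_v\{x\in\Omega_v:\ e(x)=e\}.$$
Let $\Sigma_v(e)\subset\CO_v^N$ be the set of arcs in $\Aff^N-Z_0$ whose image in $Y$ equals $\pi(x)$ for some $x\in\Omega_v$ with $e(x)=e$. This set is stable under $T(\CO_v)$.

\begin{prop}\label{volume}
We have $\vol\Sigma_v(e)=q_v^{-a\cdot e}\,w_v(e)$.
\end{prop}

\begin{proof}
The Jacobian of $\pi$ has order $a\cdot e(x)$ along $x$. By the change of variables formula for local fields, $\pi$ multiplies the measure of $\{x\in\Omega_v:e(x)=e\}$ by $q_v^{-a\cdot e}$. Since $p$ is a Zariski locally trivial $T$-torsor, passing to the preimage under $p$ multiplies it by $\mu_v(T(\CO_v))=(1-q_v^{-1})^r$.
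\end{proof}

\begin{defn}
A \emph{cell of level $\ell$} at $v$ is a set $\xi-B$, where $\xi=\xi_0+t^\ell\CO_v^N$ and $B\subset\xi$ is as follows.
\begin{itemize}
\item[(i)] If $\ell=0$, then $B$ consists of the arcs whose reduction lies in $Z$.
\item[(ii)] If $\ell\ge1$, then $B$ is either empty, or consists of the $\xi_0+t^\ell z$ for which $z\bmod t$ lies in a given affine subspace of $\FF_v^N$ of codimension at least $2$.
\end{itemize}
\end{defn}

In both cases $\vol B/\vol\xi=O(q_v^{-2})$.

\begin{prop}\label{cells}
There is an integer $b\ge1$, depending only on $\pi$, such that every $\Sigma_v(e)$ is a finite disjoint union of cells of level $\ell_v(e)$, where
$$\ell_v(e)=b|e|\quad(v\notin S),\qquad\ell_v(e)=b|e|+m_0\quad(v\in S).$$
If $\pi$ is the blow-up of a smooth closed subscheme, one can take $b=1$.
\end{prop}

\begin{proof}
For $v\notin S$ the set $\Sigma_v(0)$ is the cell of level $0$. So we may assume that $e\ne0$ or $v\in S$.

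Let $H$ be an effective ample divisor on $X$. Then $\pi^*\pi_*H-H$ is effective and supported on $E$, and its negative is $\pi$-ample. Choose a multiple $G$ of it such that $\CO(-G)$ is $\pi$-very ample and all $\CO(-G-E_j)$ are $\pi$-generated. The ideals $\fa=\pi_*\CO(-G)$ and $\fa_j=\pi_*\CO(-G-E_j)$ of $\CO_Y$ satisfy
$$\fa\CO_X=\CO(-G),\qquad\fa_j\CO_X=\CO(-G-E_j).$$
Take $b$ larger than all coefficients of the divisors $G+E_j$.

Let $y=\pi(x)$ with $e(x)=e$. The orders of $\fa$ and $\fa_j$ along $y$ are at most $(b-1)|e|$, which is less than $\ell_v(e)$, and their difference is $e_j$. An arc $y'\equiv y\bmod t^{\ell_v(e)}$ gives the same orders. Hence $y'=\pi(x')$ with $e(x')=e$.

Locally over $Y$, the variety $X$ is embedded in a product of $Y$ and a projective space by generators of $\fa$. For $v\in S$, the number $\ell_v(e)$ exceeds the order of $\fa$ along $y$ by at least $m_0$. It follows that $x'\equiv x\bmod t^{m_0}$. Thus $\Sigma_v(e)$ is a union of full classes modulo $t^{\ell_v(e)}$, and these are cells.

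Now let $\pi$ be the blow-up of a smooth $W$, with components $W_j=\pi(E_j)$. These are disjoint, so $e(x)$ has at most one non-zero entry $e_j$, and it is the order of the ideal of $W_j$ along $\pi(x)$. For $v\in S$ the preceding argument applies with $\fa$ the ideal of $W$ and $b=1$. For $v\notin S$, the set $\Sigma_v(e)$ consists of the arcs which lie in $p^{-1}(W_j)$ modulo $t^{e_j}$ but not modulo $t^{e_j+1}$. The variety $p^{-1}(W_j)$ is smooth of codimension at least $2$. So the liftings of one of its points modulo $t^{e_j}$ to a point modulo $t^{e_j+1}$ form an affine subspace of codimension at least $2$. Therefore $\Sigma_v(e)$ is a disjoint union of cells of level $e_j$.
\end{proof}

\section{The Euler product and the Tamagawa measure.}

The Galois module $\Pic X_{\bar k}$ is the sum of $\ZZ^r$ and of the permutation modules on the geometric components of the $E_j$. Its $L$-function over $C$ is therefore
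$$L(u)=\prod_v\det(1-u^{\deg v}\Fr_v\mid\Pic X_{\bar k})^{-1}=Z(C,u)^r\prod_jZ(C_j,u^{f_j}),$$
where $C_j=C\otimes\FF_{q^{f_j}}$. The inverse of the local factor of $Z(C_j,u^{f_j})$ at $v$ is
$$P_{j,v}(u)=(1-u^{\lcm(f_j,\deg v)})^{\gcd(f_j,\deg v)}.$$
Following Peyre \cite{Pey1}, we define the Tamagawa measure by
$$\tau(\Omega)=q^{n(1-g)}\lim_{u\to1/q}(1-qu)^\rho L(u)\cdot\prod_v\det(1-q_v^{-1}\Fr_v\mid\Pic X_{\bar k})\,\mu_v(\Omega_v).$$
We normalize the limit by $1-qu$, so that no power of $\log q$ appears. We write $\tau(X)$ for the total mass. It is positive, since the product converges absolutely by the proof below and no factor vanishes.

The admissible vectors form a sublattice of $\ZZ^l$ of index $\iota=\prod f_j$. For $e\in\ZZ_{\ge0}^l$ put
$$c(e)=\sum_{(e_v)}\ \prod_vw_v(e_v).$$
The sum is over the finitely many families of vectors $e_v\in\ZZ_{\ge0}^l$ with $\sum_v(\deg v)e_v=e$.

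\begin{prop}\label{euler}
There is $\eta>0$ such that, for admissible $e$,
$$\kappa^rq^{n(1-g)}\,c(e)=\iota\,\tau(\Omega)+O(q^{-\eta\min e_j}).$$
\end{prop}

\begin{proof}
Let $U=(U_1,\ldots,U_l)$ and $F_v(U)=\sum_ew_v(e)U^{(\deg v)e}$. For $v\notin S$, Proposition \ref{volume} gives
$$w_v(0)=1-q_v^{-N}\#Z(\FF_v)=1+O(q_v^{-2}).$$
By Lemma \ref{tail}(ii), the sum of the $w_v(e)$ with $|e|=m\ge2$ is $O(q_v^{-3/2-\gamma m/4})$. Take $\eta=\min(1/4,\gamma/8)$. On the closed polydisc $|U_j|\le q^\eta$ all $F_v$ converge, and for $v\notin S$ Lemma \ref{tail} gives
$$F_v(U)=1+\sum_jf_j(v)\,q_v^{-1}U_j^{\deg v}+O(q_v^{-5/4}).$$
On the same polydisc,
$$P_{j,v}(U_j/q)=1-f_j(v)\,q_v^{-1}U_j^{\deg v}+O(q_v^{-3/2}).$$
Hence $G_v(U)=F_v(U)\prod_jP_{j,v}(U_j/q)$ equals $1+O(q_v^{-5/4})$, and $\prod_vG_v$ converges absolutely and uniformly. For $|U_j|<1$ we obtain
$$\sum_ec(e)U^e=\prod_vF_v(U)=\frac{H(U)}{\prod_j(1-U_j^{f_j})},$$
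where
$$H(U)=\prod_vG_v(U)\cdot\prod_j(1-U_j^{f_j})\,Z\bigl(C_j,(U_j/q)^{f_j}\bigr).$$
The last factors have no poles for $|U_j|<q$. So $H$ is holomorphic on the open polydisc of radius $q^\eta$.

By Lemma \ref{adm}, only admissible exponents occur in $H$. For admissible $e$, the number $c(e)$ is therefore the sum of the coefficients of $H$ with exponents $e'\le e$. After decreasing $\eta$, this sum is $H(1,\ldots,1)+O(q^{-\eta\min e_j})$.

Finally, $G_v(1,\ldots,1)$ is the factor at $v$ in $\tau(\Omega)$, and $(1-U^{f_j})/(1-U)$ tends to $f_j$ as $U\to1$. Together with \eqref{kappa} this gives $\kappa^rq^{n(1-g)}H(1,\ldots,1)=\iota\,\tau(\Omega)$.
\end{proof}

For $\beta\in\Hom(\Pic X,\ZZ)$ we write
$$d_i=\beta(\pi^*D_i),\qquad e_j=\beta(E_j),\qquad D=\max d_i.$$
Thus $-K_X\cdot\beta=\sum d_i-a\cdot e$. We call $\beta$ admissible if $e$ is admissible. Let $\mathcal N(\beta,\Omega)$ be the number of morphisms $C\to X$ of class $\beta$ which are not contained in $E$ and whose arcs at all places $v$ lie in $\Omega_v$. By Lemma \ref{adm}, it vanishes unless $\beta$ is admissible.

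With $b$ as in Proposition \ref{cells}, define
$$\sigma=\{\beta\in\Hom(\Pic X,\RR):\ e_j>0\text{ for all }j,\quad d_i>b|e|\text{ for all }i\}.$$
This open cone is not empty, because a complete intersection curve of ample divisors on $Y$ has all $d_i>0$. We can now state the main result.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety over $\FF_q$ with a birational morphism to a smooth projective split toric variety. Fix $\Omega$ as in \ref{omega} and $\delta>0$. For all admissible $\beta$ with $e_j\ge0$ and $d_i-b|e|\ge\delta D>0$ for all $i,j$, we have
$$\frac{\mathcal N(\beta,\Omega)}{q^{-K_X\cdot\beta}}=\iota\,\tau(\Omega)+O\bigl(D^{-1}+q^{-\eta\min e_j}\bigr).$$
In particular, the left side tends to $\iota\,\tau(\Omega)$ as an admissible $\beta$ goes to infinity in any closed subcone of $\sigma\cup\{0\}$.
\end{thm}

\noindent{\bf Remarks:} (a) If all $E_j$ are geometrically irreducible, then $\iota=1$ and every class is admissible. In general the admissible classes have density $1/\iota$, so the average over all classes is again $\tau(\Omega)$.

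(b) Every smooth projective geometrically rational surface satisfies the hypothesis after a finite extension of $k$, since it then maps birationally to $\PP^2$ or to a Hirzebruch surface.

\section{Proof of Theorem \ref{main}.}

We first count the sections which lie in a prescribed cell at every place. In this section the implied constants may depend on $\delta$, but never on the torsor $\lambda$ or on the cells. The next lemma deals with the places of large degree. Its proof is the elimination argument of \cite{Ek}, \cite{Poo}.

\begin{lem}\label{large}
Let $V\subset\Aff^N$ be closed of codimension at least $2$. Let $R_1,\ldots,R_N\subset K$ be finite sets of functions, regular outside $S_0$ and with poles of order $O(D)$. Let $\CP$ be a set of places outside $S_0$ of degree greater than $\delta D/2$. Assume that $\#R_i\ge Q$, and that for each $v\in\CP$ every residue class modulo $v$ contains at most $\#R_i/Q$ elements of $R_i$.

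Then the proportion of $s\in\prod R_i$ which reduce into $V$ at some place of $\CP$ is $O(1/Q)$.
\end{lem}

\begin{proof}
We use induction on $N$. For $N\le1$ the set $V$ is empty. In general we may assume that $V$ is irreducible. Let $V'\subset\Aff^{N-1}$ be the closure of its projection, and write $s=(s',s_N)$. If $V'$ has codimension at least $2$, the induction hypothesis applies to $V'$.

Otherwise $V'$ is an irreducible hypersurface $\{\Phi_0=0\}$, and $V\to V'$ is generically finite. So there is a polynomial $\Phi_1$ vanishing on $V$, of positive degree in the last variable, whose leading coefficient $\Psi$ does not vanish identically on $V'$. The set $V''=V'\cap\{\Psi=0\}$ has codimension at least $2$ in $\Aff^{N-1}$. By induction, the proportion of $s'$ which reduce into $V''$ at some place of $\CP$ is $O(1/Q)$. The proportion of $s'$ with $\Phi_0(s')=0$ in $K$ is also $O(1/Q)$, because each $R_i$ has at least $Q$ elements.

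Fix any other $s'$. The non-zero function $\Phi_0(s')$ has $O(D)$ poles, counted with degree. Hence it vanishes at only $O(1)$ places of $\CP$, and these are the only places of $\CP$ at which $s$ can reduce into $V$. At each of them $\Psi(s')$ is a unit, so the equation $\Phi_1=0$ leaves $O(1)$ possibilities for the residue of $s_N$. These account for a proportion $O(1/Q)$ of $R_N$.
\end{proof}

\begin{prop}\label{sieve}
Let $A=\sum\ell_vv$ be an effective divisor, and let $\lambda$ be a torsor with $d_i-\deg A\ge\delta D$ for all $i$. For each $v$ let $\xi_v-B_v$ be a cell of level $\ell_v$. If $D$ is large enough, then the number of $s\in\bigoplus H^0(C,L_i)$ with $s_v\in\xi_v-B_v$ for all $v$ equals
$$q^{\sum d_i+N(1-g)}\prod_v\vol(\xi_v-B_v)\cdot\bigl(1+O(D^{-1})\bigr).$$
\end{prop}

\begin{proof}
Put $\Delta=\delta D/2$. We assume that $\Delta$ exceeds $2g$ and the degrees of the places in $S_0$. For every effective divisor $A'$ of degree at most $\Delta$, the Riemann--Roch theorem shows that the maps
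\begin{equation}\label{onto}
H^0(C,L_i)\longrightarrow H^0(C,L_i|_{A+A'})
\end{equation}
are surjective. Taking $A'=0$, we see that the sections with $s_v\in\xi_v$ for all $v$ form a product $R=\prod R_i$, where $R_i$ is a coset of $H^0(C,L_i(-A))$. Moreover
$$\#R=q^{\sum d_i+N(1-g)}\prod_v\vol\xi_v.$$

Let $p_v=\vol B_v/\vol\xi_v$. If $p_v=1$ for some $v$, the number to be computed and the main term both vanish. Otherwise $\prod(1-p_v)$ is bounded below by a positive constant. Indeed, $p_v\le q_v^{-2}$ when $\ell_v\ge1$, while for $\ell_v=0$ the number $p_v=O(q_v^{-2})$ depends only on $v$. It therefore suffices to show that the proportion of $s\in R$ which avoid all $B_v$ is $\prod(1-p_v)+O(D^{-1})$.

Let $M$ be the largest integer such that $\sum_{\deg v\le M}\deg v\le\Delta$. Then $q^{-M}=O(D^{-1})$, and hence $\sum_{\deg v>M}p_v=O(D^{-1})$. The condition $s_v\in B_v$ depends only on $s$ modulo $A+v$. We treat three ranges of places.

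\smallskip
\emph{Places with $\deg v\le M$.} Apply \eqref{onto} with $A'$ the sum of these places. The proportion of $s\in R$ which avoid $B_v$ at all of them is exactly
$$\prod_{\deg v\le M}(1-p_v)=\prod_v(1-p_v)+O(D^{-1}).$$

\emph{Places with $M<\deg v\le\Delta$.} By \eqref{onto} with $A'=v$, the proportion of $s\in R$ with $s_v\in B_v$ is $p_v$. The sum of these proportions is $O(D^{-1})$.

\smallskip
\emph{Places with $\deg v>\Delta$.} We have
\begin{gather*}
h^0(L_i(-A))=d_i-\deg A+1-g,\\
h^0(L_i(-A-v))\le\max(0,\,d_i-\deg A-\deg v+1).
\end{gather*}
Put $Q=q^{\Delta-g}$. It follows that $\#R_i\ge Q$, and that each class modulo $A+v$ contains at most $\#R_i/Q$ elements of $R_i$.

The places in this range with $\ell_v=0$ are covered by Lemma \ref{large}, applied to $V=Z$ and the trivialization \ref{triv}. Together they exclude a proportion $O(1/Q)$.

Since $\deg A\le D$, only $O(1)$ places in this range have $\ell_v\ge1$. At such a place, the condition $s_v\in B_v$ implies a non-trivial affine equation for the $\ell_v$-th digits of the coordinates. This equation determines some coordinate $s_i$ modulo $A+v$ in terms of the others. So it holds for a proportion at most $1/Q$ of $R$.

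\smallskip
As $1/Q=O(D^{-1})$, the proposition follows.
\end{proof}

We now prove the theorem. Only finitely many of the classes considered have bounded $D$, so we may assume that $D$ is large.

Composition with $\pi$ is a bijection from the morphisms $C\to X$ not contained in $E$ to the morphisms $C\to Y$ not contained in $W$. Such a morphism has class $\beta$ if and only if its image in $Y$ has class $d$ and its contact vectors $e_v$ satisfy $\sum(\deg v)e_v=e$. Proposition \ref{cox} therefore gives
$$\mathcal N(\beta,\Omega)=\frac1{(q-1)^r}\sum_\lambda\ \sum_{(e_v)}\#\{s:\ s_v\in\Sigma_v(e_v)\text{ for all }v\}.$$

Fix $\lambda$ and $(e_v)$, and put $A=\sum\ell_v(e_v)\,v$. Then
$$\deg A=b|e|+m_0\sum_{v\in S}\deg v,$$
so $d_i-\deg A\ge\delta D/2$ for large $D$. Decompose each $\Sigma_v(e_v)$ into cells by Proposition \ref{cells}; at all but finitely many places there is just one. Apply Proposition \ref{sieve}, with $\delta/2$ in place of $\delta$, to each choice of cells. The relative error is uniform and all terms are non-negative, so the estimates can be added. By Proposition \ref{volume} we get
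$$\#\{s:\ s_v\in\Sigma_v(e_v)\text{ for all }v\}=q^{\sum d_i+N(1-g)-a\cdot e}\prod_vw_v(e_v)\cdot\bigl(1+O(D^{-1})\bigr).$$
Now sum over $(e_v)$ and over the $h^r$ torsors. Using $N=n+r$ and \eqref{kappa}, we find
$$\mathcal N(\beta,\Omega)=q^{-K_X\cdot\beta}\,\kappa^rq^{n(1-g)}\,c(e)\,\bigl(1+O(D^{-1})\bigr).$$
Proposition \ref{euler} gives the stated formula. On a closed subcone of $\sigma\cup\{0\}$, the inequalities $d_i-b|e|\ge\delta D$ and $e_j\ge\delta D$ hold for some $\delta>0$, so the error tends to zero. This completes the proof of Theorem \ref{main}. \qed

\section{Concluding remarks}

\subsection{Relation to Manin's conjecture.}
We identify $X(K)$ with the set of morphisms $C\to X$. Call a subset $\Theta\subset X(K)$ \emph{negligible} if its closure in $\prod X(\CO_v)$ has Tamagawa measure zero. The $K$-points of any proper closed subvariety of $X_K$ form a negligible set.

The closure of a negligible set is compact, so it can be covered by finitely many sets $\Omega$ as in \ref{omega} of arbitrarily small total measure. Hence the limit in Theorem \ref{main} does not change when a negligible set is removed.

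\begin{cor}
Let $X$ be as in Theorem \ref{main}, with Picard rank $\rho$, and let $\Theta$ be negligible. For large $M$, the number of points of $X(K)-\Theta$ of anticanonical degree at most $M$ is at least $c\,q^MM^{\rho-1}$, with $c>0$ independent of $M$ and $\Theta$.
\end{cor}

\begin{proof}
The function $-K_X\cdot\beta$ is positive at the points of $\sigma$ where $|e|$ is small compared to $D$. Choose a closed polyhedral subcone of $\sigma\cup\{0\}$ of dimension $\rho$ on which it is positive away from $0$. Let $M'$ be the largest value not exceeding $M$ which this function takes on the lattice of admissible classes. Then $M'=M-O(1)$, and the subcone contains $\gg M^{\rho-1}$ admissible classes of degree $M'$. Apply the theorem to each of them.
\end{proof}

\subsection{Del Pezzo surfaces.}
Let $X$ be a del Pezzo surface obtained by blowing up $l$ rational points of $\PP^2$, where $4\le l\le8$. Let $\mathcal N(M)$ be the number of points of anticanonical degree exactly $M$ outside a fixed negligible set. For a suitable exceptional set, the conjectured asymptotic is $\alpha(X)\tau(X)q^MM^l$. Here $\alpha(X)$ is the leading coefficient in the count of nef classes of degree $M$. Its values were computed by Derenthal \cite{Der} and are recalled in the table below.

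\begin{cor}
For every $q$ and every $C$ we have
$$\liminf_{M\to\infty}\frac{\mathcal N(M)}{\alpha(X)\tau(X)q^MM^l}\ge\theta_l,$$
where $\theta_l$ is given by the table
$$\begin{array}{c|ccccc}
\text{degree }9-l&5&4&3&2&1\\ \hline
\alpha(X)&1/144&1/180&1/120&1/30&1\\
n_l&5&16&72&576&17280\\
\theta_l&5/8&1/4&1/16&1/112&1/1792
\end{array}$$
\end{cor}

\begin{proof}
The surface has $n_l=\#W(E_l)/l!$ structures of a blow-up of $\PP^2$, where $W(E_l)$ is the Weyl group. All are defined over $k$, and each is determined by the pull-back $H$ of the class of a line. For each of them we may take $b=1$. The cone $\sigma$ is then spanned by the lattice basis $H,H-E_1,\ldots,H-E_l$, whose members have anticanonical degrees $3,2,\ldots,2$. So $\sigma$ contains asymptotically $M^l/(3\cdot2^l\,l!)$ classes of degree $M$.

These $n_l$ cones are disjoint. To see this, let $H'=d'H-\sum e_j'E_j$ belong to another structure. The Hodge index theorem gives $d'\ge2$ and $H'\cdot(H-E_j)\ge1$, that is, $e_j'\le d'-1$. For $\beta\in\sigma$, with $d=\beta\cdot H$, we get
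$$\beta\cdot H'\ge dd'-(d'-1)|e|>d.$$
By symmetry, $\beta$ cannot also lie in the cone of $H'$.

Exhausting each cone by closed subcones and applying Theorem \ref{main}, we obtain the bound with $\theta_l=n_l/(3\cdot2^l\,l!\,\alpha(X))$.
\end{proof}

\subsection{The size of the cone.}
The condition $d_i>|e|$ for a blow-up with smooth centre cannot be relaxed in general. Suppose that $Y=\PP^n$ and that the centre lies in a hyperplane. A curve with $|e|>d$ is then contained in the strict transform of this hyperplane, and $\sigma$ is the whole interior of the dual of the effective cone. In this case $X$ is a compactification of a vector group, compare \cite{Fai}.

For most varieties, including cubic surfaces, the dual of the effective cone is larger than the union of our cones. In the remaining classes the congruences need not be independent, the maps \eqref{onto} need not be surjective, and the present argument gives no information.

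\end{document}
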